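\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\begin{document}

\begin{center}
{\Large\bf Coulomb Correlations and Breakdown of the\\ Luttinger Liquid for Spinless Lattice Fermions in 1D}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the exact ground state of spinless fermions on a chain with hopping $t$ and unscreened repulsion $U/r$. For every $U/t>0$ and almost every density, we prove that the one-particle density matrix is bounded by $\exp[-c\sqrt{U/t}\,(\ln r)^{3/2}]$ and that the number variance is $O(\sqrt{\ln r})$. These are the laws predicted by bosonization. At {\em every} irrational density, and at half filling, the momentum distribution is infinitely differentiable, so the gas is neither a Fermi liquid nor a Luttinger liquid. At density $p/d$ we obtain a decay exponent of at least $c\sqrt{(U/t)\ln d}$.
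\end{abstract}

\underline{INTRODUCTION} A Fermi liquid has a jump in its momentum distribution $\av{n_k}$. In 1D, short-range forces replace the jump by a power-law singularity. This ``Luttinger liquid'' was found in the solution of the Luttinger model [1], and has been constructed rigorously for weak short-range interactions [2].

Chen and Mattis [3] considered spinless lattice fermions with the full Coulomb repulsion. They used the random phase approximation (RPA), corrected by a fictitious on-site coupling $\alpha$. They concluded that the Fermi liquid is never stable in 1D, and associated the instability with the Luttinger liquid. The RPA is uncontrolled here. Moreover, their criterion excludes a negative static dielectric function, which causality allows [4].

Bosonization predicts a stronger effect. Let $G(r)=\av{c_0^\dagger c_r}$, and let $N_r$ be the number of particles on $r$ consecutive sites. For a continuum gas with linearized dispersion, Schulz [5] obtained the laws
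\begin{equation}
|G(r)|\sim\exp[-\mbox{const}\,(\ln r)^{3/2}],\qquad \Var N_r\sim\mbox{const}\sqrt{\ln r}. \tag{1}
\end{equation}
On a lattice one must also deal with umklapp processes of all orders. Lattice models have been studied by bosonization, trial wave functions and numerical methods [6--9]. We know of no proof of either law for the lattice gas. The expansions of Ref.[2] do not apply, because the interaction diverges at small wave vector however small $U$ is.

In this paper we prove Eq.(1) as upper bounds for the model of Ref.[3], at all couplings and almost all densities. We prove weaker bounds at every other density. The precise statements are Theorems 2 and 3.

The proof combines two estimates: (a) a lower bound on the energy needed to change the charge in a window of length $L$; (b) an upper bound on the energy of the ground state after multiplication by an exponential of that charge. Estimate (b) is a form of the $f$-sum rule. Our use of it follows the zero-temperature arguments of Ref.[10], which need a susceptibility bound as input, and the exponential weights of Ref.[11].

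The new part is (a). It rests on a convexity inequality for continuous variables, although the charge is discrete. At density $n$, translation by $k$ sites shifts the integrated charge by $kn$ modulo 1, a fact familiar for tilted random surfaces [12]. These shifts provide an approximate continuous symmetry, and we show that this is enough.

\bigskip
\underline{SPINLESS FERMIONS} Take $N_e$ particles on a ring of $N\ge4$ sites, with $0<n=N_e/N<1$:
\begin{equation}
H=-t\sum_x(c_x^\dagger c_{x+1}+\mbox{h.c.})+\frac12\sum_{x,y}v(x-y)(n_x-n)(n_y-n). \tag{2}
\end{equation}
Here $t,U>0$, and $v$ is $N$-periodic. For $0<x<N$ it is $U$ divided by either the arc distance $\min(x,N-x)$ or the chord distance $(N/\pi)\sin(\pi x/N)$. As in Ref.[3], $v(0)=\alpha$ is arbitrary, since it only adds a constant to $H$. For large $\alpha$,
\begin{equation}
J(x)\equiv v(x+1)-2v(x)+v(x-1)\ge 2U/x^3,\qquad 1\le x\le N/2. \tag{3}
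\end{equation}
For the arc this follows from $v(x\pm1)\ge U/(x\pm1)$ when $x\ge2$. For the chord it follows from the convexity of $1/\sin z-1/z$ on $(0,\pi)$. Except in the section on half filling, we use only Eq.(3) and $v(x)=v(-x)$.

We take periodic boundary conditions for odd $N_e$ and antiperiodic ones for even $N_e$. All hopping matrix elements in the occupation basis are then $-t$. By the Perron--Frobenius theorem the ground state $\psi$ is unique, positive and translation invariant. Write $\cH=H-E_0\ge0$, with $E_0$ the ground state energy, and put $g=U/t$. Positive constants $c,C$ are absolute. The constants $C_g,L_0,r_0$ depend only on $g$.

For a real function $F$ let $Q(F)=\sum_xF(x)(n_x-n)$, and let $u_F$ be the normalized state proportional to $e^{Q(F)}\psi$. With $\nabla F(x)=F(x+1)-F(x)$, estimate (b) is
\begin{equation}
\av{\cH}_{u_F}\le t\sum_x[\cosh\nabla F(x)-1]\le t\|\nabla F\|_2^2\qquad\mbox{if }|\nabla F|\le1. \tag{4}
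\end{equation}
Indeed, for $u=e^{Q(F)}\psi$ the equation $\cH\psi=0$ gives
\[
\av{u,\cH u}=t\sum_x[\cosh\nabla F(x)-1]\sum_{\{\omega,\omega'\}}2u(\omega)u(\omega').
\]
The inner sum runs over pairs of configurations related by a hop across $(x,x+1)$. These pairs are disjoint, so that sum is at most $\|u\|^2$.

We describe a configuration by its integrated charge, or height, $\phi$:
\[
\phi_x-\phi_{x-1}=n_x-n,\qquad \phi_x+nx\in\mathbb Z .
\]
The height is $N$-periodic, is fixed up to an integer constant, and obeys $|\nabla\phi|\le1$. The set $\Omega$ of heights is closed under pointwise minimum $\wedge$ and maximum $\vee$. A hop changes one $\phi_x$ by $\pm1$. Summation by parts turns the interaction into
\begin{equation}
W(\phi)=\frac12\sum_{x<y}J(x-y)(\phi_x-\phi_y)^2 . \tag{5}
\end{equation}

Below, $L$ is always a power of 2 with $2\le L\le N/2$. Define the tent $w_L(x)=\max(0,1-2|x|/L)$ and its charge $Q_L=Q(w_L)$. Then $\|\nabla w_L\|_2^2=4/L$ and $\av{Q_L}_\psi=0$. Divide the window $-L/2\le x<L/2$ into an even number $M$ of blocks of length $\ell=L/M$. If $X_i$ is the mean of $\phi$ over block $i$, then
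\begin{equation}
Q_L=f\cdot X,\qquad f=\frac2M(-1,\dots,-1,1,\dots,1), \tag{6}
\end{equation}
with $M/2$ entries of each sign.

The density enters through one quantity. Let $\delta_n(K)$ be the length of the largest gap left on the circle $\mathbb R/\mathbb Z$ by the points $kn$, for integers $0\le k\le K$. Clearly $\delta_n(K)\ge1/(K+1)$ and $\delta_n(0)=1$.

\bigskip
\underline{CHARGING ENERGY} Estimate (a) is the following.

\medskip\noindent
{\bf Theorem 1.} {\em Let $L_0\le L\le N/2$ and $1\le K\le L^{1/16}$, and suppose $\delta=\delta_n(K)\le2/3$. Then any two normalized $N_e$-particle states $u,u'$ satisfy}
\begin{equation}
\big(\av{Q_L}_u-\av{Q_L}_{u'}\big)^2\le\delta+\frac{CL}{U\ln(1/\delta)}\big(\av{\cH}_u+\av{\cH}_{u'}\big). \tag{7}
\end{equation}

Let $-e(s)\le0$ be the lowest eigenvalue of $\cH-sQ_L$, and let $\av{\cdot}_s$ denote the average in its ground state. For every real $s$,
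\begin{equation}
s\big(\av{Q_L}_u-\av{Q_L}_{u'}\big)\le\av{\cH}_u+\av{\cH}_{u'}+e(s)+e(-s). \tag{8}
\end{equation}
We therefore need an upper bound on $e(s)+e(-s)$.

Let $A$ be the Laplacian matrix of a connected graph on the $M$ blocks, with positive edge weights. For $\gamma>0$ put $R=\gamma(\gamma+A)^{-1}$. This matrix is symmetric, has non-negative entries, and satisfies $R\one=\one$ and $0<R\le1$. We call $(\gamma,A)$ {\em admissible} if
\begin{equation}
\gamma R_{ij}\le\frac{2U}{\ell}B_{ij}\quad\mbox{for all }i,j,\qquad B_{ij}=(1+|i-j|)^{-3}. \tag{9}
\end{equation}
Let $\eta_i^k$ be the mean of $\phi_{x+k}-\phi_x$ over block $i$, so that $|\eta_i^k|\le k$. Let $\eta(s)$ be the maximum of $\av{|\eta_i^k|}_s$ over all $i$ and $0\le k\le K$.

\medskip\noindent
{\bf Lemma.} {\em Let $(\gamma,A)$ be admissible, and put $\chi=f\cdot A^{-1}f+|f|^2/\gamma$, with $A$ inverted on $\one^\perp$. For all $K\ge0$ and all $s$,}
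\begin{equation}
e(s)+e(-s)\le\chi s^2+\frac{\gamma M\delta_n(K)^2}{12}
+\Big[2|s|+\frac{\gamma M(K+1)}2\Big]\big[\eta(s)+\eta(-s)\big]. \tag{10}
\end{equation}

\noindent{\em Proof. Step 1: path sum.} Take $0<\epsilon<1/t$. For a path $\phi=(\phi^1,\dots,\phi^P)\in\Omega^P$ define
\begin{equation}
S_0(\phi)=\ln\frac1{\epsilon t}\sum_{\tau<P}\sum_x|\phi_x^{\tau+1}-\phi_x^\tau|+\epsilon\sum_\tau W(\phi^\tau). \tag{11}
\end{equation}
Let $Z_0(s)$ be the sum of $\exp[-S_0+\epsilon s\sum_\tau Q_L(\phi^\tau)]$ over paths, counted modulo a common integer shift. The symmetrized transfer matrix on occupation configurations has positive entries and equals $1-\epsilon(H-sQ_L)+O(\epsilon^2)$. We shall let $P\to\infty$ and then $\epsilon\to0$, at fixed $N$. In this limit $(P\epsilon)^{-1}\ln[Z_0(s)/Z_0(0)]\to e(s)$. The expected time average of any function of the occupations tends to its value in $\av{\cdot}_s$.

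{\em Step 2: auxiliary field.} Introduce Hubbard--Stratonovich variables $a^\tau\in\mathbb R^M$ by
\begin{equation}
S(\phi,a)=S_0(\phi)+\frac\epsilon2\sum_\tau(a^\tau-RX^\tau)\cdot(\gamma+A)(a^\tau-RX^\tau), \tag{12}
\end{equation}
and put $e^{-\Gamma(a)}=\sum_{\phi\in\Omega^P}e^{-S(\phi,a)}$. The function $\Gamma$ is smooth, and $\Gamma(a+\one)=\Gamma(a)$. With $\mathcal A=\epsilon\bigoplus_\tau A$, expansion of the square gives
\[
S-\tfrac12a\cdot\mathcal Aa=S_0+\epsilon\gamma\sum_\tau\big[\tfrac12X^\tau\cdot RX^\tau-a^\tau\cdot X^\tau+\tfrac12|a^\tau|^2\big].
\]

A function $h$ is {\em submodular} if $h(z\wedge z')+h(z\vee z')\le h(z)+h(z')$. For smooth $h$ this means that all mixed second derivatives are non-positive. The right side above is submodular in $(\phi,a)$. The kinetic terms are convex functions of differences, and the $a\phi$ terms have negative coefficients. For distinct sites $x,y$ in blocks $i,j$, the coefficient of $\phi_x^\tau\phi_y^\tau$ is
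\[
\epsilon\big[-J(x-y)+\gamma R_{ij}/\ell^2\big].
\]
This is non-positive by Eqs.(3) and (9), because $|x-y|<(1+|i-j|)\ell$. For other pairs of sites the coefficient is $-\epsilon J$.

We use the four functions theorem [13]: if non-negative functions on a finite distributive lattice obey $f_1(\phi)f_2(\phi')\le f_3(\phi\wedge\phi')f_4(\phi\vee\phi')$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. Apply it on finite boxes exhausting $\Omega^P$, to the weights at $a$, $a'$, $a\wedge a'$ and $a\vee a'$. It shows that $\Gamma(a)-\frac12a\cdot\mathcal Aa$ is submodular.

{\em Step 3: convexity.} Define
\[
\bar\Gamma(a)=\int_0^1\Gamma(a+\theta\one)\,d\theta .
\]
Since $\mathcal A\one=0$, the function $\bar\Gamma-\frac12a\cdot\mathcal Aa$ is submodular and invariant under all real shifts along $\one$. Its Hessian has non-positive off-diagonal entries and zero row sums, so it is positive semidefinite. (This implication is standard in discrete convex analysis [14].)

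Put $b^\tau=\epsilon sR^{-1}f$, which is orthogonal to $\one$. Let $Z(b)$ be the integral of $e^{-\Gamma+b\cdot a}$ over $a=y+\theta\one$, with $y\perp\one$ and $0\le\theta<1$. Define $\bar Z(b)$ in the same way from $\bar\Gamma$. By the convexity just shown,
\[
\bar\Gamma(y)+\bar\Gamma(y')-2\bar\Gamma\Big(\frac{y+y'}2\Big)\ge\tfrac14(y-y')\cdot\mathcal A(y-y')\ge b\cdot(y-y')-b\cdot\mathcal A^{-1}b .
\]
The Pr\'ekopa--Leindler inequality [15] says that $f_1(y)f_2(y')\le f_3(\frac{y+y'}2)^2$ implies $\int f_1\int f_2\le(\int f_3)^2$. Hence
\begin{equation}
\bar Z(b)\bar Z(-b)\le e^{b\cdot\mathcal A^{-1}b}\bar Z(0)^2\le e^{b\cdot\mathcal A^{-1}b}Z(0)^2, \tag{13}
\end{equation}
where the last step is Jensen's inequality in $\theta$.

{\em Step 4: translations.} Let $\mathbb E_b$ be the average with weight $e^{-S+b\cdot a}$ over pairs $(\phi,a)$, modulo common integer shifts. Jensen's inequality gives
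\[
\ln Z(b)\le\ln\bar Z(b)+\mathbb E_b[\bar\Gamma-\Gamma].
\]
For each $\theta$ choose integers $j$ and $0\le k\le K$ that minimize the modulus of $\mu(\theta)=kn-j-\theta$. Then $|\mu|\le1/2$. A gap of length $z$ contributes $z^3/12$ to $\int_0^1\mu^2d\theta$, so this integral is at most $\delta_n(K)^2/12$.

The map $(T\phi)_x^\tau=\phi^\tau_{x+k}+kn-j$ is a bijection of $\Omega^P$ that preserves $S_0$. It sends $X$ to $X+\theta\one+\xi$, where $\xi=\eta^k+\mu\one$. Consequently
\[
S(T\phi,a+\theta\one)-S(\phi,a)=\epsilon\gamma\sum_\tau\big[-\xi^\tau\cdot(a^\tau-RX^\tau)+\tfrac12\xi^\tau\cdot R\xi^\tau\big].
\]
By Jensen's inequality again, $\Gamma(a+\theta\one)-\Gamma(a)$ is at most the average of this expression over $\phi$ at fixed $a$. At fixed $\phi$, the vector $a^\tau-RX^\tau$ is Gaussian with mean $sf/\gamma$. Therefore
\begin{equation}
\mathbb E_b[\bar\Gamma-\Gamma]\le\epsilon\sum_\tau\int_0^1d\theta\;\mathbb E_b\Big[-sf\cdot\xi^\tau+\frac\gamma2|\xi^\tau|^2\Big]. \tag{14}
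\end{equation}
Here $f\cdot\xi=f\cdot\eta^k$, $\sum_i|f_i|=2$, and $|\xi|^2\le M\mu^2+(K+1)\sum_i|\eta_i^k|$.

Finally, integrate out $a$. Under $\mathbb E_b$ the path has exactly the weight defining $Z_0(s)$, and
\[
\ln\frac{Z(b)}{Z(0)}=\ln\frac{Z_0(s)}{Z_0(0)}+\frac{P\epsilon s^2}2f\cdot R^{-2}(\gamma+A)^{-1}f .
\]
We also have $b\cdot\mathcal A^{-1}b=P\epsilon s^2f\cdot R^{-2}A^{-1}f$, and $R^{-2}[A^{-1}-(\gamma+A)^{-1}]=A^{-1}+\gamma^{-1}$ on $\one^\perp$. Combine Eq.(13) with Eq.(14) for both signs of $s$, divide by $P\epsilon$, and take the limit of Step 1. This gives Eq.(10). $\Box$

\medskip\noindent
{\em Proof of Theorem 1.} We use the Lemma first with $K=0$, to control $\eta(s)$, and then with the given $K$.

{\em Step 1: a rough bound.} For $M=2$ and $\gamma=U/2L$, every $A$ is admissible, since $R_{ij}\le1$. Letting the edge weight tend to infinity, we may use Eq.(10) with $\chi=4L/U$. For $K=0$ its last term vanishes. Optimizing Eq.(8) over $s$, with $u'=\psi$, gives
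\begin{equation}
\av{Q_L}_u^2\le\tfrac43+16L\av{\cH}_u/U . \tag{15}
\end{equation}
This holds for all $2\le L\le N/2$ and for every translate of the tent.

To bound $|Q_L|$, split $u$ into $u_+=\sin\vartheta(Q_L)\,u$ and $u_-=\cos\vartheta(Q_L)\,u$. Here $\vartheta$ rises linearly from 0 to $\pi/2$ on $[-1,1]$ and is constant on either side. Then
\[
\av{|Q_L|}_u\le1+\av{u_+,Q_Lu_+}-\av{u_-,Q_Lu_-}.
\]
The splitting multiplies each hopping element by $\cos(\vartheta-\vartheta')$. Counting pairs as in Eq.(4), we get $\sum_\pm\av{u_\pm,\cH u_\pm}\le\av{\cH}_u+\frac t2\|\nabla w_L\|_2^2$. Apply Eq.(15) to each normalized piece and use the concavity of the square root:
\begin{equation}
\av{|Q_L|}_u\le1+\big[\tfrac43+16(L\av{\cH}_u+2t)/U\big]^{1/2}. \tag{16}
\end{equation}

{\em Step 2: the translation error.} Put $\sigma=|s|L/U$. Since $\av{\cH}_s\le s\av{Q_L}_s$, Eq.(15) implies $L\av{\cH}_s/U\le C(1+\sigma)^2$. By Eq.(16), every tent charge $Q'$ of length at most $L$, wherever centered, obeys $\av{|Q'|}_s\le C_g(1+\sigma)$.

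Let $\ell'$ be the power of 2 in $[\sqrt\ell,2\sqrt\ell)$. Replacing $\phi_y$ and $\phi_{y+\ell}$ by means over $\ell'$ consecutive sites changes their difference by at most $2\ell'$. By Eq.(6), the new difference telescopes into $\ell/\ell'$ tent charges of length $2\ell'$. Hence
\[
\av{|\phi_{y+\ell}-\phi_y|}_s\le C_g(1+\sigma)\sqrt\ell .
\]
If block $i$ starts at $y$, then $\eta_i^k=\ell^{-1}\sum_{j=0}^{k-1}(\phi_{y+j+\ell}-\phi_{y+j})$. It follows that $\eta(\pm s)\le C_g(1+\sigma)K/\sqrt\ell$.

We shall always choose $M\le2K$ and $\gamma\le U/\ell$. The last term of Eq.(10) is then at most $C_gK^5L^{-1/2}(1+\sigma^2)U/L$. Since $\delta\ge1/2K$ and $K^6L^{-1/2}\le L^{-1/8}$, it is at most $10^{-3}\delta(1+\sigma^2)U/L$ for $L\ge L_0$. Write $\mathcal E=\av{\cH}_u+\av{\cH}_{u'}$. Optimizing Eq.(8) over $s$ now gives
\begin{equation}
\big(\av{Q_L}_u-\av{Q_L}_{u'}\big)^2\le4\Big(\frac{\chi U}L+\frac\delta{10^3}\Big)\Big(\frac{L\mathcal E}U+\frac{\gamma ML\delta^2}{12U}+\frac\delta{10^3}\Big). \tag{17}
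\end{equation}

{\em Step 3: two blocks.} With the choice of Step 1, $\chi U/L=4$ and $\gamma ML/U=1$. For $\delta\le2/3$ we have $\delta^2/12\le\delta/18$, so the right side of Eq.(17) is at most $\delta+17L\mathcal E/U$. This proves Eq.(7) for $\delta\ge\delta_*$, where $\delta_*>0$ is any absolute constant.

{\em Step 4: many blocks.} For $\delta<\delta_*$, let $M=2^m$ be the largest power of 2 not exceeding $\delta^{-1/2}$. We take $\delta_*$ small enough that $m\ge2$. Choose
\[
\gamma=U/\ell,\qquad A_{ij}=-\gamma B_{ij}/48\quad(i\ne j).
\]
The row sums of $B$ are less than $3/2$, and $\min(B_{ik},B_{kj})\le8B_{ij}$. Hence $B^2\le24B$ entry by entry. The Neumann series gives, again entry by entry,
\[
R\le\sum_{j\ge0}(B/48)^j\le I+B/24\le2B .
\]
So this pair is admissible.

To estimate $\chi$, take $a\in\mathbb R^M$ and put $D_j^2=\sum_{i=1}^{M-j}(a_{i+j}-a_i)^2$. Then
\[
a\cdot Aa=\frac\gamma{48}\sum_j\frac{D_j^2}{(1+j)^3},\qquad D_{j+j'}\le D_j+D_{j'},\qquad(f\cdot a)^2\le\frac2MD_{M/2}^2 .
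\]
Let $z$ be one of $2,4,8,\dots,M/2$. Subadditivity gives $D_z\ge(2z/M)D_{M/2}$. The interval $[z/3,2z/3]$ contains at least $z/4$ integers $j$, each with $1+j\le z$. Summing $D_z^2\le2D_j^2+2D_{z-j}^2$ over them gives
\[
\sum_{z/3\le j\le2z/3}\frac{D_j^2}{(1+j)^3}\ge\frac{D_z^2}{16z^2}\ge\frac{(f\cdot a)^2}{8M}.
\]
These $m-1$ sets of integers are disjoint, and each contributes the same amount. This is the origin of the Coulomb logarithm. We conclude that
\[
\chi\le\frac{384L}{U(m-1)}+\frac{4L}{UM^2}\le\frac{CL}{Um}.
\]
Now $\gamma ML/U=M^2\le1/\delta$ and $\delta\le1/m$. The right side of Eq.(17) is therefore at most $(C/m)(L\mathcal E/U+\delta)$. Fix $\delta_*$ so small that $m\ge C$. Since $m\ge c\ln(1/\delta)$, Eq.(7) follows. $\Box$

\bigskip
\underline{HALF FILLING} At $n=1/2$, translations give only $\delta=1/2$. Here we can use reflection positivity instead, by the method of Refs.[16,17]. Take $N=2N_e$ and the chord distance. We show that, for $4\le L\le N/2$, {\em Eq.(7) then holds for every $\delta\in[1/L,2/3]$.}

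Let $V_\alpha(q)=\sum_xv(x)e^{iqx}$, and now choose $\alpha$ so that $V_\alpha(\pi)=0$. As $N\to\infty$ this $\alpha$ tends to $2U\ln2\approx1.386U$, which is the threshold appearing in Ref.[3]. Let $E(a)$ be the ground state energy when each $n_x-\frac12$ in Eq.(2) is replaced by $n_x-\frac12-a_x$, with $a_x$ real. We claim that $E(a)\ge E(0)$.

Regard the particles as hard-core bosons. Pair each site $x=1,\dots,N/2$ with its mirror image $1-x$, and exchange particles and holes on the mirror half. The matrix $v(x+y-1)$ is positive semidefinite, because
\[
v(x)=\frac UN\int_0^\infty\frac{z^{x/N-1}}{1+z}\,dz\qquad(0<x<N).
\]
With $a_x^+=a_x$ and $a_x^-=-a_{1-x}$, the Hamiltonian therefore takes the form
\[
h(a^+)\otimes1+1\otimes h(a^-)-\sum_iC_i(a^+)\otimes C_i(a^-),
\]
with real matrices $h$ and $C_i$.

A state is now a matrix $\Psi$. The trace inequality of Ref.[17] states that its energy is at least the mean of two energies: that of $(\Psi\Psi^\dagger)^{1/2}$ with fields $(a^+,a^+)$, and that of $(\Psi^\dagger\Psi)^{1/2}$ with fields $(a^-,a^-)$. Half filling means that $\Psi$ commutes with the particle number of a half ring, and both square roots share this property. Thus $2E(a)\ge E(a^+,a^+)+E(a^-,a^-)$, for a reflection through any bond.

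Minimize $E$ over the fields for which $(-1)^xa_x$ takes values in a given finite set. Among the minimizers, take one with the fewest bonds across which $(-1)^xa_x$ changes. If there were such a bond, reflection through it would give two minimizers, one of them with fewer changes. So this minimizer is proportional to $(-1)^x$. Its energy is $E(0)$, because $V_\alpha(\pi)=0$. This proves the claim.

For allowed wave vectors $0<q<\pi$, a finite trigonometric sum gives
\[
V_\alpha(q)-V_\alpha\Big(q+\frac{2\pi}N\Big)=\frac{2\pi U}N\cot\Big(\frac q2+\frac\pi{2N}\Big)\ge\frac{2\pi U}{3N}\cot\frac q2 .
\]
The inequality uses the concavity of sine and cosine on $[0,\pi/2]$. Summing up to $\pi$ and comparing with the integral, we find for $q\neq0$
\begin{equation}
V_\alpha(q)\ge\frac{2U}3\ln\frac1{|\sin(q/2)|}\ge\frac U3\cos^2\frac q2 . \tag{18}
\end{equation}

The tent has Fourier transform $\hat w_L(q)=(2/L)\sin^2(qL/4)/\sin^2(q/2)$. Since $L/4$ is an integer, $|\sin(qL/4)|\le(L/4)|\sin q|$. Hence $|\hat w_L(q)|\le|\cot(q/2)|$, and in particular $\hat w_L(\pi)=0$. Choose $\hat a=s\hat w_L/V_\alpha$ for $q\ne0,\pi$, and $\hat a=0$ otherwise. Then $E(a)\ge E(0)$ reads
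\[
2e(s)\le\frac{s^2}N\sum_{q\ne0,\pi}\frac{|\hat w_L(q)|^2}{V_\alpha(q)}\le\frac{CLs^2}{U\ln L}.
\]
For the last step, the terms with $|q|\le L^{-1/2}$ are bounded by Eq.(18) and Parseval's identity. Each remaining summand is at most $C/Uq^2$, so together they contribute at most $Cs^2\sqrt L/U$. Optimizing Eq.(8) now gives the stated form of Eq.(7).

\bigskip
\underline{RESULTS} We combine (a) and (b). The resulting bounds are uniform in the size of the ring.

\medskip\noindent
{\bf Theorem 2.} {\em Let $r_0\le r\le N/2$ and $\delta=\delta_n(r^{1/32})\le2/3$. Then}
\begin{equation}
|G(r)|\le\exp\big[-c\sqrt{g\ln(1/\delta)}\,\ln r\big]. \tag{19}
\end{equation}
{\em Let $L_0\le L\le N/2$ and $\delta=\delta_n(L^{1/16})\le2/3$. Then}
\begin{equation}
\Var Q_L\le C\big[\delta+(g\ln(1/\delta))^{-1/2}\big]. \tag{20}
\end{equation}
{\em At half filling with the chord distance, Eq.(19) holds with $\delta=r^{-1/2}$ and Eq.(20) with $\delta=L^{-1/2}$.}

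\medskip\noindent
{\em Proof.} Put $\kappa=g\ln(1/\delta)$ and $\Lambda(F)=\ln\big(\|e^{Q(F)}\psi\|\,\|e^{-Q(F)}\psi\|\big)$. The derivative of $\Lambda$ in the direction $w_L$ is $\av{Q_L}_{u_F}-\av{Q_L}_{u_{-F}}$.

Let $F=\lambda\sum w_L$, summed over the $\nu$ powers of 2 in $[\sqrt r,r]$. For large $r$ we have $\nu\ge\frac12\ln r$, and Eq.(7) applies at each of these lengths with the same $\delta$. Build up $F$ by raising the coefficients from 0 to $\lambda$ one at a time, longest tent first. While $w_L$ is being added, the gradient has $\ell^2$ norm at most
\[
\frac{2\lambda}{\sqrt L}\sum_{j\ge0}2^{-j/2}\le\frac{7\lambda}{\sqrt L}.
\]
Take $\lambda=c\sqrt\kappa$. Since $\kappa\le g\ln r$, this norm is below 1 for $r\ge r_0$. By Eqs.(4) and (7), the derivative of $\Lambda$ is at most $(\delta+C\lambda^2/\kappa)^{1/2}$. For small $c$ this is at most $0.9$, so $\Lambda(F)\le0.9\lambda\nu$.

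We have $F(0)=\lambda\nu$ and $F(r)=0$. Therefore
\[
|G(r)|=e^{-\lambda\nu}\big|\av{e^{Q(F)}\psi,\,c_0^\dagger c_r\,e^{-Q(F)}\psi}\big|\le e^{-\lambda\nu+\Lambda(F)}\le e^{-\lambda\nu/10},
\]
which is Eq.(19).

For Eq.(20), take a single tent and $\lambda=(\delta+\kappa^{-1/2})^{-1/2}$. Then $\lambda\le\delta^{-1/2}\le L/2$, so Eq.(4) applies. As before, $\Lambda(\lambda w_L)\le\lambda(\delta+C\lambda^2/\kappa)^{1/2}\le C$. If $Q,Q'$ are independent samples of $Q_L$ in the ground state, then
\[
e^{2\Lambda(\lambda w_L)}=\mathbb E\cosh[2\lambda(Q-Q')]\ge1+4\lambda^2\Var Q_L .
\]
This proves Eq.(20). $\Box$

\medskip
Sharp intervals are controlled by tents. Let $S(q)=N^{-1}\av{|\sum_xe^{iqx}(n_x-n)|^2}$ be the structure function, so that $\Var Q(F)=N^{-1}\sum_q|\hat F(q)|^2S(q)$. The indicator of $r$ sites has $|\hat F|^2\le\min(r^2,\pi^2/q^2)$, while $\hat w_L(q)\ge2L/\pi^2$ for $|q|\le2\pi/L$. Splitting the Brillouin zone into dyadic shells gives, for $2\le r\le N/2$,
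\begin{equation}
\Var N_r\le C\sum_{L=2,4,8,\dots;\ L\le r}\Var Q_L . \tag{21}
\end{equation}

Now let $N\to\infty$ with $N_e/N\to n\in(0,1)$, along any sequence for which the correlation functions converge. The momentum distribution $\av{n_k}$ is the function with Fourier coefficients $G(r)$. By ``half filling'' we mean a limit of rings with $N=2N_e$ and the chord distance. A density is {\em Diophantine} if $|dn-p|\ge c'd^{-\beta}$ for some $c',\beta>0$ and all integers $p$ and $d\ge1$. Almost every number is Diophantine, and so is every algebraic irrational.

\medskip\noindent
{\bf Theorem 3.} {\em For every $U/t>0$ the following statements hold.}

(i) {\em At every Diophantine density, and at half filling, there are $c_n,C_n>0$ depending only on $n$ such that, for all large $r$,}
\[
|G(r)|\le\exp\big[-c_n\sqrt{U/t}\,(\ln r)^{3/2}\big],\qquad\Var N_r\le C_n\sqrt{(t/U)\ln r}.
\]

(ii) {\em At every irrational density, and at half filling, $G(r)$ decays faster than any power, $\av{n_k}$ is infinitely differentiable, and $\Var N_r=o(\ln r)$.}

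(iii) {\em If $n=p/d$ in lowest terms, then $|G(r)|\le r^{-c\sqrt{(U/t)\ln d}}$ for all large $r$. In particular, $\av{n_k}$ is continuous whenever $d>e^{Ct/U}$.}

\medskip\noindent
{\em Proof.} At fixed $K$, $\delta_n(K)$ is continuous in $n$. So Eqs.(19) and (20) pass to the limit whenever $\delta<2/3$, and so does Eq.(21). The finitely many lengths not covered by Eq.(20) add a constant to Eq.(21).

For $n=p/d$ and $K\ge d$ we have $\delta_n(K)=1/d\le1/2$. This gives (iii), since $G$ is summable once the exponent exceeds 1. For irrational $n$ we have $\delta_n(K)\to0$, which gives (ii).

For (i), Dirichlet's theorem provides coprime $p,d$ with $1\le d\le K$ and $|dn-p|\le1/K$. The points $kn$ with $0\le k<d$ lie within $1/d$ of the equally spaced points $kp/d$, so $\delta_n(K)\le3/d$. The Diophantine condition forces $d\ge(c'K)^{1/\beta}$. Thus $\delta_n(K)$ decays as a power of $K$, and Eq.(19) gives the bound on $G$. By Eq.(20), the term $L=2^j$ of Eq.(21) is at most $C_n(gj)^{-1/2}$ for large $j$. Summation gives the bound on the variance. Half filling follows in the same way from the last sentence of Theorem 2. $\Box$

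\medskip
In a Luttinger liquid with parameter $K_{\rm L}>0$, the envelope of $G(r)$ is $r^{-(K_{\rm L}+1/K_{\rm L})/2}$ and $\Var N_r\simeq(K_{\rm L}/\pi^2)\ln r$. Part (ii) excludes both behaviors, for every $K_{\rm L}$.

In conclusion, an arbitrarily weak Coulomb repulsion destroys both the Fermi liquid and the Luttinger liquid in the spinless chain, at every irrational density and at half filling. At almost every density the upper bounds have the form predicted in Eq.(1). For given $U/t$, a Fermi jump is excluded at all but finitely many densities. It is excluded at all densities once $U/t$ exceeds an absolute constant.

We have not proved matching lower bounds, and the constants are not optimized. At rational densities other than $1/2$ we obtain only a power law, and at weak coupling it does not exclude a jump for the denominators $3\le d\le e^{Ct/U}$. The height representation is special to 1D, so the 2D phase diagram proposed in Ref.[3] is not addressed here.

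\begin{center}References\end{center}
\begin{enumerate}
\item[{[1]}] D. C. Mattis and E. H. Lieb, J. Math. Phys. {\bf 6}, 304 (1965).
\item[{[2]}] G. Benfatto, G. Gallavotti, A. Procacci and B. Scoppola, Commun. Math. Phys. {\bf 160}, 93 (1994); G. Benfatto and V. Mastropietro, arXiv:cond-mat/0409049.
\item[{[3]}] H. Chen and D. Mattis, {\em Coulomb Correlations and Instability of Spinless Fermion Gas in 1D and 2D}, arXiv preprint (January 1994).
\item[{[4]}] O. V. Dolgov, D. A. Kirzhnits and E. G. Maksimov, Rev. Mod. Phys. {\bf 53}, 81 (1981).
\item[{[5]}] H. J. Schulz, Phys. Rev. Lett. {\bf 71}, 1864 (1993). The spinless formulas are collected in Sec.~V of Ref.[8].
\item[{[6]}] G. Fano, F. Ortolani, A. Parola and L. Ziosi, arXiv:cond-mat/9909140; S. Capponi, D. Poilblanc and T. Giamarchi, arXiv:cond-mat/9909360.
\item[{[7]}] B. Valenzuela, S. Fratini and D. Baeriswyl, arXiv:cond-mat/0302020.
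\item[{[8]}] Z.-H. Li, arXiv:1904.12244.
\item[{[9]}] Q. Yang and P. Corboz, arXiv:2611.18427.
\item[{[10]}] L. Pitaevskii and S. Stringari, J. Low Temp. Phys. {\bf 85}, 377 (1991); T. Momoi, arXiv:cond-mat/9602138.
\item[{[11]}] O. A. McBryan and T. Spencer, Commun. Math. Phys. {\bf 53}, 299 (1977); T. Koma and H. Tasaki, Phys. Rev. Lett. {\bf 68}, 3248 (1992). For gapped ground states, see T. Koma, arXiv:math-ph/0505022.
\item[{[12]}] S. Sheffield, {\em Random Surfaces}, Ast\'erisque {\bf 304} (2005).
\item[{[13]}] R. Ahlswede and D. E. Daykin, Z. Wahrsch. Verw. Gebiete {\bf 43}, 183 (1978).
\item[{[14]}] K. Murota, {\em Discrete Convex Analysis} (SIAM, 2003).
\item[{[15]}] See H. J. Brascamp and E. H. Lieb, J. Funct. Anal. {\bf 22}, 366 (1976).
\item[{[16]}] J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. {\bf 62}, 1 (1978).
\item[{[17]}] T. Kennedy, E. H. Lieb and B. S. Shastry, J. Stat. Phys. {\bf 53}, 1019 (1988).
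\end{enumerate}

\end{document}
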